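# Extensions of typical area-preserving surface flows are ergodic or reducible

Claude

*Autonomous unpublished manuscript*

**Abstract.** For almost every locally Hamiltonian flow on a compact surface, we prove that the real extension of a minimal component by *any* smooth mean-zero observable is either ergodic or isomorphic to the trivial extension. Frączek and Ulcigrai proved this for minimal flows and observables in a subspace of codimension $g$, on which ergodic integrals have no power growth. We remove that restriction, and we allow saddle loops and perfect saddles of any multiplicity. In particular, we prove a conjecture of Berk, Frączek and Trujillo for almost every flow. The main step is that, over almost every interval exchange, every mean-zero cocycle that is constant on the exchanged intervals is ergodic or a coboundary. The proof uses entropy methods from the theory of self-similar measures.

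## 1. Introduction

Let $(\phi_t)$ be a smooth area-preserving (locally Hamiltonian) flow on a closed connected oriented surface $\mathcal M$ of genus $g$. A function $f:\mathcal M\to\mathbb R$ defines the extension
$$\Phi^f_t(x,y)=\Big(\phi_tx,\ y+\int_0^tf(\phi_sx)\,ds\Big),$$
which preserves an infinite measure on $\mathcal M\times\mathbb R$. It can be ergodic only if $f$ has mean zero. It is *reducible* if it is conjugate to $\Phi^0$ by a map $(x,y)\mapsto(x,y+G(x))$ with $G$ continuous, and *measurably reducible* if $G$ is only measurable.

A saddle is *perfect of multiplicity* $m\ge2$ if the local Hamiltonian is $\operatorname{Im}z^m$ in some chart. Non-degenerate saddles have $m=2$. "Almost every flow" refers to Katok's fundamental class. We use only that the Poincaré maps of the minimal components of almost every flow lie in any prescribed full-measure set of interval exchange transformations (IETs); see [FU3] and [BFT, §2].

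### Previous results

Ergodic extensions of flows with a saddle in genus one were obtained in [FrL] and [FaL]. For $g\ge2$, Frączek and Ulcigrai proved a dichotomy, first for self-similar flows [FU1] and then for almost every minimal flow with non-degenerate saddles [FU3, Theorem 1.2]. In both papers $f$ must lie in the kernel of $g$ invariant distributions $D_1,\dots,D_g$. On this kernel, $\Phi^f$ is reducible if $f$ vanishes at all saddles and is ergodic otherwise. Outside it, ergodic integrals grow like a power of time, and the tightness estimates behind the proofs fail.

Berk, Frączek and Trujillo [BFT] treated perfect saddles, again excluding power growth. They covered minimal flows, and hyperelliptic components of flows with one saddle. They conjectured the corresponding result for arbitrary saddle loops [BFT, Conjecture 2.3].

For cocycles over IETs with power growth, ergodicity was known for piecewise linear cocycles of nonzero slope over self-similar IETs [CF], and for step functions with additional jumps in generic positions [CR], [ABT]. Neither feature occurs for minimal flows. For cocycles that are constant on the exchanged intervals, power growth has been a source of *non*-ergodic examples [FU2].

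### New results

**Theorem A.** *For almost every minimal locally Hamiltonian flow with non-degenerate saddles on a surface of genus $g\ge2$, the following holds for every $f\in C^{2+\epsilon}(\mathcal M)$ of mean zero. If $f$ vanishes at all saddles and $D_1(f)=\dots=D_g(f)=0$, then $\Phi^f$ is reducible. In every other case $\Phi^f$ is ergodic.*

The new cases are all those in which some $D_i(f)\neq0$. They include observables supported away from the saddles. By Hopf's ratio ergodic theorem, the ergodic integrals of all these observables equidistribute in $\mathbb R$ along almost every orbit.

**Theorem B.** *For almost every locally Hamiltonian flow with perfect saddles of multiplicity at most $m$, saddle loops being allowed, the following holds. Let $\mathcal M'$ be a minimal component and let $f\in C^m(\mathcal M)$ have mean zero on $\mathcal M'$. Then $\Phi^f$ on $\mathcal M'\times\mathbb R$ is ergodic or measurably reducible. It is ergodic if the integrals of $f$ between consecutive returns to a transversal are unbounded. In particular, Conjecture 2.3 of* [BFT] *holds for almost every flow.*

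Both theorems follow from a result on skew products $T_\varphi(x,y)=(Tx,y+\varphi(x))$. Let $T$ be an IET of $I=[0,1)$ with $d\geq 2$ intervals $I_\alpha=[l_\alpha,r_\alpha)$, length vector $\lambda$, and irreducible combinatorial data $\pi=(\pi_0,\pi_1)$, which give the order of the intervals before and after the exchange.

Put $\kappa_0(x)=-\ln x$, and $\kappa_b(x)=x^{-b}$ for $0<b<1$. Call $\varphi$ *admissible* if on each $I_\alpha$
$$\varphi(x)=P^+_\alpha(x-l_\alpha)+P^-_\alpha(r_\alpha-x)+\varphi_{\rm ac}(x),$$
where the $P_\alpha^\pm$ are finite linear combinations of the $\kappa_b$ and $\varphi_{\rm ac}$ is absolutely continuous on each $I_\alpha$. We also require the "geometric type" condition of [FU1]: one of $P^+_{\pi_0^{-1}(1)},P^+_{\pi_1^{-1}(1)}$ vanishes, and so does one of $P^-_{\pi_0^{-1}(d)},P^-_{\pi_1^{-1}(d)}$. No symmetry or sign condition is imposed.

Call $u\in L^1(I)$ *tame* if there are $C,\beta>0$ such that, for every $\delta\in(0,1)$, $u$ is within $C\delta^\beta$ in $L^1$ of a function of BV norm at most $C/\delta$.

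**Theorem C.** *For every irreducible $\pi$ and almost every $\lambda$, the following holds for every admissible $\varphi$ of mean zero.*

1. *If some $P^\pm_\alpha\ne0$, or if $\int\varphi_{\rm ac}'\ne0$, then $T_\varphi$ is ergodic.*
2. *Suppose $\varphi$ is constant on each $I_\alpha$. Then $T_\varphi$ is ergodic unless $\varphi$ lies in the stable space $E^s$ of the Kontsevich–Zorich cocycle. In that case $\varphi$ is a coboundary with continuous transfer function.*
3. *If all $P_\alpha^\pm$ vanish, $\int\varphi'=0$ and $\varphi'$ is tame, then $\varphi$ is cohomologous, with continuous transfer function, to a cocycle as in* (2).

The full-measure set does not depend on $\varphi$. The examples of [FU2] show that (2) is false for some IETs.

### Method

For (2), Rauzy–Veech induction represents the distribution of Birkhoff sums as a mixture of convolutions. We show that each convolution becomes flat at unit scale. Following Shmerkin's approach to Bernoulli convolutions [Sh], we split it into a factor with power Fourier decay and a factor of full entropy.

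The decay comes from the Erdős–Kahane argument, used for translation flows in [BS]; see also [AF]. The mean-zero condition lets us eliminate its exceptional set entirely. Full entropy comes from a non-stationary version of Hochman's theorem [Ho], which we prove using the variance summation idea of Kittle and Kogler [KK].

For (1), we develop the recurrence and density-point argument of [CF], [CR] and [ABT]. The new point is that the singularities of a Birkhoff sum cannot cancel. Part (3) is the correction argument of [MMY1].

## 2. Renormalization

Logarithms are to base 2. Vectors carry the maximum norm. For a matrix, $\|B\|$ is the corresponding operator norm and $\min B$ is the least entry. We write $S_n$ for Birkhoff sums. The *visit vector* of an orbit segment counts its visits to the exchanged intervals. The translation vector of $T$ is $\Omega\lambda$, where $\Omega$ is an antisymmetric integer matrix determined by $\pi$.

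Fix a loop at $\pi$ in the Rauzy diagram whose matrix has all entries at least 2. Let $\Delta$ be the set of normalized length vectors whose Rauzy path begins with this loop. It is relatively compact in the open simplex. The first return map of Rauzy–Veech renormalization to $\Delta$, and each of its powers, has projective branches onto $\Delta$ with uniformly bounded distortion. These maps are ergodic for an invariant probability measure equivalent to Lebesgue measure [AF, §§2 and 4]. Let $\mathcal R$ be a large power, specified below.

Put $T_0=T$. Obtain $T_1$ by inducing until the first entry into $\Delta$ and then applying $\mathcal R$. Obtain $T_{k+1}$ from $T_k$ by applying $\mathcal R$. We view $T_k$ as the first return map of $T$ to an interval $I^k$, with exchanged intervals $I^k_\alpha$, lengths $\lambda^k$ and normalized lengths $\bar\lambda^k$.

Let $B_k(\beta,\alpha)$ be the number of visits of $I^{k+1}_\beta$ to $I^k_\alpha$ before it returns to $I^{k+1}$. Put
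$$B_{k,n}=B_{n-1}\cdots B_k,\qquad Q_k=\|B_{0,k}\|.$$
The towers over the intervals $I_\alpha^k$ are the *towers of level $k$*. Their floors partition $I$, and their largest height is $Q_k$. For a function $u$ on $I$, let $u_k$ be the induced cocycle on $I^k$. If $h\in\mathbb R^d$ is viewed as a step function, then $h_k=B_{0,k}h$ and $\langle h_k,\lambda^k\rangle=\langle h,\lambda\rangle$.

We use the following known facts.

* The function $\log\|B\|$ is integrable. The top Lyapunov exponent $\theta_1>0$ exceeds the second exponent $\theta_2$, and $\lambda^\perp$ is the sum of the Oseledets spaces other than the top one [Z1], [Z2].
* There is a linear map $\partial$ with kernel $\Omega\mathbb R^d$ such that $|\partial B_kv|=|\partial v|$ for all $v$; see [Ve] and [FU1, §2.2].
* The exponents on $\Omega\mathbb R^d$ are nonzero [Fo] and symmetric about zero.

On the natural extension we therefore have Oseledets splittings $\mathbb R^d=E^s_k\oplus E^c_k\oplus E^u_k$, with $E^s_k\oplus E^u_k=\ker\partial$. The space $E^s=E^s_0$ depends only on $T$. Let $\chi_0$ be the least positive exponent.

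We take the power $\mathcal R$ so large that each step is a concatenation of three Rauzy paths whose matrices have all entries at least 2, and that $\int\log\min B>\max(\theta_2,0)$. The latter is possible because $\min B_{k,k+p}\ge\|B_{k+1,k+p-1}\|$, and the logarithm of the right side has mean at least $(p-2)\theta_1$. Fix an integer $M$ and numbers $\theta,\theta'$ with
$$\max(\theta_2,0)<\theta<\theta'<(1-1/M)\int\log\min B .$$

Almost every $T$ has the following properties.

**(R1)** The lengths are rationally independent, $T$ satisfies Keane's condition, and $T$ is uniquely ergodic. We have $\lambda^k_\alpha\asymp|I^k|\asymp1/Q_k$. Every tower of level $k+1$ has height at least $2Q_k$.

**(R2)** For every $\epsilon>0$ there is $\delta>0$, independent of $T$, with the following property. For large $n$, every $\mathcal S\subset[0,n)$ with $\#\mathcal S\le\delta n$ satisfies $\sum_{k\in\mathcal S}\log\|B_k\|\le\epsilon n$. In particular $\|B_k\|=2^{o(k)}$.

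**(R3)** There are $\eta\in(0,1)$ and numbers $K_k\ge\|B_k\|$ such that the upper density of $\{k:K_k>K\}$ tends to $0$ as $K\to\infty$, and for all $k,n\ge0$:

* (a) $\|B_{k,k+n}\|\le K_k2^{2\theta_1n}$ and $\prod_{k\le l<k+n,\ M\nmid l}\min B_l\ge K_k^{-1}2^{\theta'n}$.
* (b) If $v\perp\lambda^k$ and $\gamma$ is the visit vector of a $T_k$-orbit segment within one passage through a tower of level $k+n$, then $|\langle v,\gamma\rangle|\le K_k2^{\theta n}|v|$.
* (c) $|\langle z,\bar\lambda^k\rangle|\ge K_k^{-1}|z|^{-d}$ for $z\in\mathbb Z^d\setminus\{0\}$.
* (d) If $u$ has mean zero on $I^k$, its Birkhoff sums of length $N$ under $T_k$ are bounded by $K_k\|u\|_{BV}N^{1-\eta}$.
* (e) $|v|\le K_k|\partial v|$ for $v\in E^c_k$.

Property (R1) is classical. Property (R2) follows from the ergodic theorem applied to $(\log\|B\|-L)^+$ with $L$ large.

For (R3), the ergodic theorem reduces us to checking that the best constant in each inequality is finite almost everywhere. For (a), use Oseledets' theorem and the ergodicity of $\mathcal R^M$. For (b), the left side is at most $2\sum_{l<n}\|B_{k+l}\|\,|B_{k,k+l}v|$. For (c), apply the Borel–Cantelli lemma to the elementary bound
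$$\operatorname{Leb}\{\bar\lambda:|\langle z,\bar\lambda\rangle|\le\epsilon\}\le C\epsilon/|z|. \tag{2.1}$$
Part (d) is Zorich's deviation estimate [Z2], in the form given in [MMY1, §2]. Part (e) holds because $\partial$ is injective on $E^c_k$.

Finally, bounded distortion gives:

**(R4)** Conditionally on the first $k\ge1$ steps, the density of $\bar\lambda^k$ is bounded by a constant independent of $k$ and of those steps.

## 3. Reduction to step functions

Tame functions form a vector space containing BV. Suppose $u$ is $C^1$ inside each $I_\alpha$ and
$$|u'(x)|\le C\operatorname{dist}(x,\partial I_\alpha)^{\beta-2}\quad\text{for some }\beta\in(0,1). \tag{3.1}$$
Then $u$ is tame, as one sees by truncating at distance $\delta$ from the endpoints. In particular, admissible cocycles are tame.

**Lemma 3.1.** *If $u$ is tame and has mean zero, there is $\nu>0$ such that*
$$\Big\|\max_{j\le N}|S_ju|\Big\|_{L^1(I)}\le CN^{1-\nu},\qquad \|u_k\|_{L^1(I^k)}\le CQ_k^{-\nu}.$$

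*Proof.* We may take the BV approximations to have mean zero. By (R3d), the two quantities are at most $C(\delta^{-1}N^{1-\eta}+N\delta^\beta)$ and $C(\delta^{-1}Q_k^{1-\eta}|I^k|+\delta^\beta)$. Take $\delta=N^{-\eta/2}$ and $\delta=Q_k^{-\eta/2}$ respectively. ∎

*Proof of Theorem C(3) and of the coboundary statement in C(2).* Cutting an orbit into passages through towers gives
$$\sup_N\|S_Nu\|_\infty\le2\sum_k\|B_k\|\,\|u_k\|_\infty .$$
Over an IET satisfying Keane's condition, a function with bounded Birkhoff sums that is uniformly continuous on each $I_\alpha$ is a coboundary with continuous transfer function [MMY2, §3.4]. This applies whenever $\|u_k\|_\infty$ decays exponentially, and in particular to $u\in E^s$.

Let $\varphi$ be as in (3). By Lemma 3.1 applied to $\varphi'$, the oscillation of $\varphi_k$ on each $I^k_\alpha$ is $O(2^{-\nu k})$. Let $a_k$ be the vector of mean values of $\varphi_k$ on these intervals. Then
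$$\delta_k:=a_{k+1}-B_ka_k=O(\|B_k\|2^{-\nu k}).$$
Write $\delta_k=\delta_k^s+\delta_k^{cu}$, with $\delta^s_k\in E^s_{k+1}$ and $\delta_k^{cu}\in E^c_{k+1}\oplus E^u_{k+1}$. By Oseledets' theorem, the projections onto these spaces have norm $2^{o(k)}$. Moreover, for $\epsilon>0$ and $k\le n$,
$$\|B_{k,n}|_{E^s_k}\|\le C_\epsilon2^{\epsilon k-\chi_0(n-k)/2},\qquad \|B_{k,n}^{-1}|_{E_n^c\oplus E_n^u}\|\le C_\epsilon2^{\epsilon n}.$$
Hence the series $h=a_0+\sum_{k\ge0}B_{0,k+1}^{-1}\delta_k^{cu}$ converges, and
$$a_n-h_n=\sum_{k<n}B_{k+1,n}\delta_k^s-\sum_{k\ge n}B_{n,k+1}^{-1}\delta_k^{cu}$$
decays exponentially. So $\varphi-h$ is a coboundary with continuous transfer function, and $h$ has mean zero. ∎

## 4. Full entropy for sums of independent variables

This section does not involve IETs. For a finitely valued real random variable $Y$, define as in [Va]
$$H(Y;r)=\int_0^1H(\lfloor Y/r+t\rfloor)\,dt,\qquad e_s(Y)=H(Y;2^s)-H(Y;2^{s+1}),$$
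where the integrand is a Shannon entropy. Clearly
$$-\log\sup_y\mathbb P(y\le Y<y+r)\le H(Y;r)\le\log(2+r^{-1}\operatorname{diam}Y). \tag{4.1}$$

The number $e_s(Y)$ is the conditional entropy of a grid of mesh $2^s$ given a grid of mesh $2^{s+1}$ that it refines, averaged over translations. So it lies in $[0,1]$, is translation invariant, and is concave in the law of $Y$. Consequently
$$e_s(Y+Y')\ge e_s(Y)\quad\text{if $Y,Y'$ are independent.} \tag{4.2}$$

Let $U$ be uniform on $[0,1]$ and independent of $Y$, and let $p$ be the density of $Y-2^sU$. Put $\tilde p=p(\cdot+2^s)$, and define the overlap $o_s(Y)=\int\min(p,\tilde p)$. With $\mathsf h$ the binary entropy function,
$$e_s(Y)=\frac12\int(p+\tilde p)\,\mathsf h\Big(\frac p{p+\tilde p}\Big).$$
We have $2\min(u,1-u)\le\mathsf h(u)\le2\sqrt{u(1-u)}$. Together with the Cauchy–Schwarz inequality, this gives
$$o_s(Y)\le e_s(Y)\le\sqrt{2o_s(Y)}. \tag{4.3}$$

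**Lemma 4.1.** *There is an absolute constant $C_0$ with the following property. For $c>0$ and $b\in\mathbb N$ there is $J=J(c,b)$ such that, if $W_1,\dots,W_J$ are independent and $e_s(W_j)\ge c$ for all $j$, then*
$$e_{s+b}(W_1+\dots+W_J)\ge1-C_02^{-b}.$$

*Proof.* By scaling, assume $s=0$. Put $o=c^2/2$. By (4.3), we can couple two copies $(W,U)$ and $(W',U')$ of $(W_j,U)$ so that $W-U=W'-U'-1$ with probability at least $o$. On this event $1-U\le W'-W\le2$. Thus $a_j=(W'-W)/2$ lies in $[o/4,1]$ with probability at least $o/2$.

If $\varepsilon_j$ is an independent fair sign, then $(W+W')/2+\varepsilon_ja_j$ has the law of $W_j$. Make this construction independently for each $j$. Condition on all the pairs $(W,W')$, and on the signs $\varepsilon_j$ for which $a_j\notin[o/4,1]$. The sum becomes a translate of $Z=\sum\varepsilon_ja_j$, taken over the remaining indices. If $J$ is large, the standard deviation $\sigma$ of $Z$ is at least $4^b$ with probability at least $1-2^{-b}$.

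By the $L^1$ Berry–Esseen theorem [Go], $Z$ can be coupled to a centred Gaussian $Z'$ of variance $\sigma^2$ with
$$\mathbb E|Z-Z'|\le C\sigma^{-2}\sum a_j^3\le C.$$
The densities of $Z-2^bU$ and $Z'-2^bU$ then differ by at most $2C2^{-b}$ in $L^1$. The second density differs from its translate by $2^b$ by at most $2^b/\sigma$. So $o_b(Z)\ge1-2C2^{-b}-2^b/\sigma$. Conclude by (4.3) and concavity. ∎

**Proposition 4.2.** *Let $\xi_0,\xi_1,\dots$ be independent and finitely valued, and write $\xi_{[s,s')}=\sum_{s\le r<s'}\xi_r$. Suppose that, for some $c\in(0,1)$, the lower density of*
$$\mathcal S_m=\Big\{s:\sum_{cm\le i\le m}e_{s-i}(\xi_{[s,s+m)})\ge cm\Big\}$$
*tends to $1$ as $m\to\infty$. Then $\frac1S\sum_{0\le s<S}e_s(\xi_{[0,S)})\to1$ as $S\to\infty$.*

*Proof.* Choose $m_j\to\infty$ with $cm_{j+1}\ge2m_j$. For $s\ge0$ put
$$W_j(s)=\xi_{[s+\lceil cm_j\rceil,\ s+2m_j)}.$$
For fixed $s$ these variables are independent. Let $\omega_j(s)=1$ if $s\geq0$ and $e_s(W_j(s))\ge c/2$, and let $\omega_j(s)=0$ otherwise.

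If $cm_j\le i\le m_j\le s$, then $W_j(s-i)$ contains all the summands of $\xi_{[s,s+m_j)}$. So (4.2) gives
$$\frac1{m_j}\sum_{i=1}^{m_j}\omega_j(s-i)\ge\frac c2\qquad\text{for }s\in\mathcal S_{m_j},\ s\ge m_j. \tag{4.4}$$

Suppose the conclusion fails. Then there are $\epsilon>0$ and a sequence $S\to\infty$ for which at least $\epsilon S$ values $s<S$ satisfy $e_s(\xi_{[0,S)})<1-\epsilon$. Call these values bad. Regard $\omega$ as a point of $\{0,1\}^{\mathbb N\times\mathbb Z}$, and let $\mathbb P$ be a weak limit of the uniform distributions on its first $S$ shifts in the variable $s$. The measure $\mathbb P$ is shift invariant.

Fix $a$ with $C_02^{-a}<\epsilon$. For any $L\ge a$, Lemma 4.1 and (4.2) show that every bad $s\in[L,S-2m_L]$ satisfies
$$\sum_{j\le L}\omega_j(s-b)<J(c/2,b)\qquad\text{for all }a\le b\le L.$$
This condition involves finitely many coordinates, so its version at $s=0$ has $\mathbb P$-probability at least $\epsilon$. Letting $L\to\infty$, we find that the shift-invariant event
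$$F=\Big\{\sum_j\omega_j(-b)<\infty\text{ for all large }b\Big\}$$
has $\mathbb P(F)\ge\epsilon$.

By Poincaré recurrence, $\sum_j\omega_j(0)<\infty$ almost surely on $F$. Hence $\mathbb E[1_F\omega_j(0)]\to0$ as $j\to\infty$. But invariance and (4.4) give
$$\mathbb E[1_F\omega_j(0)]=\mathbb E\Big[1_F\frac1{m_j}\sum_{i=1}^{m_j}\omega_j(-i)\Big]\ge\frac c2(\epsilon-o(1)),$$
a contradiction. ∎

## 5. Step cocycles: proof of Theorem C(2)

Let $h\perp\lambda$ and $h\notin E^s$. Then $\chi=\lim\frac1k\log|h_k|$ is either $0$ or at least $\chi_0$.

### 5.1 An ergodicity criterion

For $x\in I$, let $x_k\in I^k_{\alpha_k}$ be the point below $x$ in the base of its tower of level $k$. Let $\gamma_k$ be the visit vector of the $T_k$-orbit from $x_{k+1}$ up to, but excluding, $x_k$. Put $X_k=\langle h_k,\gamma_k\rangle$. Then $X_0+\dots+X_{n-1}$ is the Birkhoff sum of $h$ from $x_n$ to $x$.

The floors of a given tower of level $n$ have equal length, and they correspond bijectively to the possible sequences $(\alpha_k,\gamma_k)_{k<n}$. Choose $x$ according to Lebesgue measure, and condition on $x_n$ and on all the letters $\alpha_k$. Then $\gamma_0,\dots,\gamma_{n-1}$ are independent. Each $\gamma_k$ is uniform on a set $\Gamma_k$ of $B_k(\alpha_{k+1},\alpha_k)$ vectors, one for each visit of $I^{k+1}_{\alpha_{k+1}}$ to $I^k_{\alpha_k}$. (A similar disintegration of self-similar measures appears in [GSSY].)

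Given $k_0$ and the sequence of letters, let $\mu_n$ be the conditional law of $\sum_{k_0\le k<n}X_k$. We use $\hat\mu(t)=\int e^{-2\pi ity}d\mu(y)$.

**Lemma 5.1.** *Suppose that $\|\psi*\mu_n\|_1\to0$ for every $k_0$, every sequence of letters, and every $\psi$ with $\hat\psi\in C_c^\infty(\mathbb R\setminus\{0\})$. Then $T_h$ is ergodic.*

*Proof.* Let $F$ be $T_h$-invariant with $|F|\le1$, and put $G(x,\cdot)=F(x,\cdot)*\psi$. Then
$$G(x,y)=G\Big(x_n,\ y-\sum_{k<n}X_k\Big).$$
Average over $\gamma_{k_0},\dots,\gamma_{n-1}$. For every floor $P$ of level $k_0$ and every $y$, this gives
$$\Big|\int_PG(x,y)\,dx\Big|\le\mathbb E\|\psi*\mu_n\|_1 .$$
The right side tends to zero by dominated convergence. The floors generate the Borel sets, so $G=0$.

Using countably many $\psi$, we find that for almost every $x$ the Fourier transform of $F(x,\cdot)$ is supported at $0$. Thus $F(x,\cdot)$ is a bounded polynomial, hence a constant. Since $T$ is ergodic, $F$ is constant. ∎

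Fix $k_0$ and a sequence of letters. Write $\mu_n=\mu_n'*\mu_n''$, where $\mu_n'$ collects the levels $k$ divisible by $M$ and $\mu_n''$ collects the others.

### 5.2 Fourier decay

The next proposition is the only further restriction that we place on $T$.

**Proposition 5.2.** *For almost every $T$ the following holds. For every $h\in\lambda^\perp\setminus E^s$ and every compact $\mathcal K\subset\mathbb R\setminus\{0\}$ there is $\delta>0$ such that, for all large $n$ and all $t\in\mathcal K$,*
$$\#\{i<n:\operatorname{dist}(th_{Mi},\mathbb Z^d)\ge\delta\}\ge\delta n .$$

*Proof.* Put $A_i=B_{Mi,M(i+1)}$. Consider sequences $z_0,\dots,z_n\in\mathbb Z^d$ such that

* $|z_0|\le n$;
* $|z_{i+1}-A_iz_i|\le\|A_i\|$ for all $i<n$;
* $z_{i+1}=A_iz_i$ for all but at most $\delta_0n$ indices.

Let $Z_n$ be the set of their last terms. It depends only on the first $Mn$ renormalization steps, and not on $h$. We have
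$$\#Z_n\le(2n+1)^d\sum_{\mathcal S\subset[0,n),\ \#\mathcal S\le\delta_0n}\ \prod_{i\in\mathcal S}(3\|A_i\|)^d .$$
By (R2), we can fix $\delta_0>0$ so that, almost surely, $\#Z_n\le2^{\chi_0n/4}$ for large $n$.

Condition on a choice of the first $Mn$ steps for which this bound holds. By (R4) and (2.1), the probability that some $z\in Z_n$ satisfies
$$|z|\ge2^{\chi_0n/2}\quad\text{and}\quad|\langle z,\bar\lambda^{Mn}\rangle|\le1 \tag{5.1}$$
is at most $C2^{-\chi_0n/4}$. By the Borel–Cantelli lemma, for almost every $T$ and all large $n$, no element of $Z_n$ satisfies (5.1). Fix such a $T$.

*Case $\chi>0$.* Let $z_i$ be a nearest integer vector to $th_{Mi}$. For large $n$, uniformly in $t\in\mathcal K$, the first two conditions above hold. Also $z_n$ satisfies (5.1), because $h_{Mn}\perp\lambda^{Mn}$. Hence $z_n\notin Z_n$, and so $z_{i+1}\ne A_iz_i$ for more than $\delta_0n$ indices. For each of them,
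$$\operatorname{dist}(th_{Mi},\mathbb Z^d)\ge\frac1{2\|A_i\|}.$$
If $K$ is large, at most $\delta_0n/2$ indices have $\|A_i\|>K$. This proves the claim.

*Case $\chi=0$.* Here $h\in E^s_0\oplus E^c_0$ and $\partial h\ne0$. Since $|\partial h_k|=|\partial h|$, property (R3e) gives $c\le|h_k|\le CK_k$ for some $c,C>0$. Suppose $K_k\le K$, and let $z$ be a nearest integer vector to $th_k$. If $z=0$, the distance is at least $c|t|$. Otherwise $|z|$ is bounded, and
$$|th_k-z|\ge|\langle z,\bar\lambda^k\rangle|\ge K^{-1}|z|^{-d}.$$
For large $K$, this applies to at least half of the indices $k=Mi$ with $i<n$. ∎

**Corollary 5.3.** *For each compact $\mathcal K\subset\mathbb R\setminus\{0\}$ there is $c>0$ such that $\sup_{\mathcal K}|\hat\mu_n'|\le2^{-cn}$ for large $n$.*

*Proof.* We first show that $\Gamma_k-\Gamma_k$ contains a basis of $\mathbb Z^d$; compare the return words in [BS]. Let $I^k\supset I'\supset I''\supset I^{k+1}$ be the intervals given by the three parts of the step. The middle matrix is positive, so $I''$ lies in the leftmost exchanged interval of $I'$. All points of $I''$ therefore have the same $T_k$-itinerary until they return to $I'$. This itinerary includes a visit to $I^k_{\alpha_k}$.

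For each letter $\beta$, the tower over $I^{k+1}_{\alpha_{k+1}}$ visits $I''_\beta$ at least twice. Consider its first visit to $I''_\beta$ and its next visit to $I''$, and follow each to the first visit to $I^k_{\alpha_k}$. The two resulting elements of $\Gamma_k$ differ by row $\beta$ of the Rauzy–Veech matrix from $I^k$ to $I''$. That matrix is unimodular, so its rows form a basis.

It follows that $|\mathbb Ee^{2\pi i\langle v,\gamma_k\rangle}|=1$ only for $v\in\mathbb Z^d$. Only finitely many sets $\Gamma_k$ can occur when $\|B_k\|\le K$. By compactness, there is $\rho=\rho(K,\delta)<1$ such that $|\mathbb Ee^{2\pi itX_k}|\le\rho$ whenever $\|B_k\|\le K$ and $\operatorname{dist}(th_k,\mathbb Z^d)\ge\delta$. For large $K$, Proposition 5.2 and (R3) show that a fixed positive proportion of the multiples $k<n$ of $M$ satisfy both conditions. ∎

### 5.3 Entropy

**Proposition 5.4.** $H(\mu_n'';1)\ge(\chi-o(1))n$.

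*Proof.* We may assume $\chi>0$. Group the levels by the size of $h_k$:
$$k(s)=\min\{k\ge k_0:|h_k|\ge2^s\},\qquad \xi_s=\sum_{k(s)\le k<k(s+1),\ M\nmid k}X_k .$$
Then $k(s)\sim s/\chi$. So for $0<\chi'<\chi$ and large $n$, the summands of $\xi_{[0,\lfloor\chi'n\rfloor)}$ are among those defining $\mu''_n$. By (4.2), it suffices to verify the hypothesis of Proposition 4.2.

Call $s$ *$K$-regular* if $k(s)>k_0$ and $K_{k(s)-1},K_{k(s)}\le K$. At most $1+\log\|B_{k-1}\|$ values of $s$ have $k(s)=k>k_0$. By (R2) and (R3), the lower density of $K$-regular integers therefore tends to $1$ as $K\to\infty$. We shall find $c>0$, independent of $K$, such that all $K$-regular $s$ belong to $\mathcal S_m$ once $m$ is large in terms of $K$.

*Constants.* Put $\epsilon=(\theta'-\theta)/5$, $\Theta=3\theta_1$ and $C_1=\Theta(d+1)^2/\eta$. Fix an integer $L\ge\max(2,C_1/\epsilon)$, and set
$$c_1=\frac1{2d\Theta L^d},\qquad c=\frac{\min(\epsilon c_1,1)}2,\qquad n_i=L^i\lfloor c_1m\rfloor,\qquad N_i=2^{\Theta n_i}\quad(0\le i\le d).$$
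Thus $N_d^d\le2^{m/2}$. Let $s$ be $K$-regular, and put $k=k(s)$ and $v=h_k$. Then $2^s\le|v|\le K2^s$. For large $m$, (R3a) gives $\|B_{k,k+n_i}\|\le N_i$.

*Step 1: only short orbit segments have very small sums.* We know nothing about the Diophantine properties of $v$. We therefore select a scale by pigeonholing on rational subspaces, in the spirit of [Ra]. Let
$$V_i=\operatorname{span}\{\gamma\in\mathbb Z^d:|\gamma|\le N_i,\ |\langle v,\gamma\rangle|\le2^{s-m}\}.$$
If $V_d=\mathbb R^d$, Cramer's rule would give $|v|\le d!\,N_d^{d-1}2^{s-m}<2^s$. So $V_0\subset\dots\subset V_d$ are proper subspaces, and $V_i=V_{i+1}$ for some $i<d$. Taking cofactors, we obtain a nonzero integer vector $z\perp V_i$ with $|z|\le d!\,N_i^{d-1}\le N_i^d$. Put $n=n_{i+1}$.

Let $\gamma$ be the visit vector of a $T_k$-orbit segment of length $N\le N_{i+1}$, and suppose $|\langle v,\gamma\rangle|\le2^{s-m}$. Then $\langle z,\gamma\rangle=0$. By (R3d), $|\gamma-N\bar\lambda^k|\le3KN^{1-\eta}$. Together with (R3c), this gives
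$$NK^{-1}|z|^{-d}\le N|\langle z,\bar\lambda^k\rangle|\le3dK|z|N^{1-\eta}.$$
Hence, for large $m$,
$$N+1\le2^{C_1n_i}\le2^{\epsilon n}. \tag{5.2}$$

*Step 2: an entropy gap.* Let $W=\sum_{k\le l<k+n,\ M\nmid l}X_l$, and fix arbitrary values of $\gamma_l$ for $M\mid l$. By (R3a), there are at least $K^{-1}2^{\theta'n}$ equally likely choices of the remaining $\gamma_l$. They specify distinct positions in the $T_k$-tower over $I^{k+n}_{\alpha_{k+n}}$. The difference between two values of $W$ is the Birkhoff sum of $v$ between the two positions.

By (5.2), at most $2^{\epsilon n}$ choices put $W$ in a given interval of length $2^{s-m}$. By (R3b), $\operatorname{diam}W\le K^22^{s+\theta n}$. For large $m$, (4.1) now gives
$$H(W;2^{s-m})\ge(\theta'-2\epsilon)n,\qquad H(W;2^{s-\lceil cm\rceil+1})\le(\theta+\epsilon)n+cm .$$
Subtracting, we obtain
$$\sum_{cm\le j\le m}e_{s-j}(W)\ge2\epsilon n-cm\ge cm.$$

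Finally, $|h_l|\le N_dK2^s<2^{s+m}$ for $k\le l\le k+n$, so $k(s+m)>k+n$. Thus $\xi_{[s,s+m)}$ contains all the summands of $W$. By (4.2), $s\in\mathcal S_m$. ∎

### 5.4 Conclusion

Let $\psi$ be as in Lemma 5.1, and let $c$ be given by Corollary 5.3 for the support of $\hat\psi$. Both $\mu_n'$ and $\mu_n''$ are supported in $[-R_n,R_n]$, where
$$R_n=1+\sum_{k<n}\|B_k\||h_k|=2^{(\chi+o(1))n}.$$

Put $p_i=\mu_n''([i,i+1))$. At most $4R_n$ of these numbers are nonzero, and their Shannon entropy is at least $H(\mu_n'';1)-1$. By Proposition 5.4,
$$\sum_ip_i\log(4R_np_i)=o(n).$$
The negative terms have sum at least $-1$. So the intervals with $4R_np_i>2^{cn}$ have total mass $o(1)$. Let $\tilde\mu_n$ be the restriction of $\mu_n''$ to the other intervals. Then
$$\|\psi*\tilde\mu_n\|_2^2\le\|\psi*\tilde\mu_n\|_\infty\|\psi\|_1\le C2^{cn}/R_n .$$
Plancherel's theorem and Corollary 5.3 give
$$\|\psi*\mu_n'*\tilde\mu_n\|_2^2\le C2^{-cn}/R_n.$$
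Applying the Cauchy–Schwarz inequality on $[-2R_n-n,\,2R_n+n]$, we obtain
$$\|\psi*\mu_n\|_1\le o(1)+C\sqrt{n2^{-cn}}+\int_{|y|>n}|\psi|\longrightarrow0 .$$
Lemma 5.1 completes the proof of Theorem C(2). ∎

## 6. Singular cocycles: proof of Theorem C(1)

Let $\varphi$ be as in C(1). Call an integer $n$ *$K$-good* if $2Q_{k+1}<n\le2Q_{k+2}$ for some $k\ge1$ with $K_k,\dots,K_{k+3}\le K$. We discard the countably many orbits of the endpoints.

### 6.1 Recurrence at good times

**Lemma 6.1.** *There is $K$ with the following property. For every $U\subset I$ of positive measure and every $\epsilon>0$, there are arbitrarily large $K$-good $n$ and points $x\in U\cap T^{-n}U$ with $|S_n\varphi(x)|<\epsilon$.*

*Proof.* Let $\nu$ be given by Lemma 3.1 for $\varphi$. Call $k\ge1$ exceptional if one of $K_{k-1},\dots,K_{k+2}$ exceeds $K$. By (R2) and (R3), we can choose $K$ so that, for large $m$,
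$$\prod_{k<m,\ k\text{ exceptional}}\|B_k\|\le2^{\nu m/2}.$$

Let $N=2Q_m$ with $m$ large. By Lemma 3.1 and the ergodic theorem, some $x$ satisfies $\max_{j\le N}|S_j\varphi(x)|\le CN^{1-\nu}$ and visits $U$ at least $|U|N/2$ times before time $N$. By pigeonholing, there is a set $D$ of at least $cN^\nu\ge c2^{\nu m}$ such visit times $j$ at which the values $S_j\varphi(x)$ differ pairwise by less than $\epsilon$. Here $c>0$ does not depend on $m$.

Fix $k_1\ge2$, and suppose that no difference of elements of $D$ is both $K$-good and larger than $2Q_{k_1}$. Let $d_k$ be the largest number of points of $D$ in a closed interval of length $2Q_k$. We always have $d_{k+1}\le\|B_k\|d_k$. If $k\ge k_1$ is not exceptional, no difference lies in $(2Q_k,2Q_{k+1}]$, so $d_{k+1}=d_k$. Therefore
$$\#D=d_m\le(2Q_{k_1}+1)2^{\nu m/2},$$
which is false for large $m$.

So there are $i<j$ in $D$ with $n=j-i$ good and larger than $2Q_{k_1}$. The point $T^ix$ has the required properties. ∎

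Fix this $K$. From now on $n$ is large and $K$-good. Constants may depend on $T$, $\varphi$ and $K$.

### 6.2 The singularities of a Birkhoff sum

Put $\mathcal E_n=\{T^il_\alpha:|i|\le n,\ \alpha\text{ any letter}\}\cup\{1\}$.

**Lemma 6.2.** *Every orbit segment of length $n$ meets every subinterval of $I$ of length $C/n$. For each $R$ there is $c_R>0$ such that distinct elements of $(\mathcal E_n-\mathcal E_n)\cap[-R/n,R/n]$ differ by at least $c_R/n$.*

*Proof.* Let $k$ be as in the definition of a good time. All floors of levels $k,\dots,k+3$ have length $\asymp1/n$. A segment of length $n$ contains a full passage through a tower of level $k+1$, so it meets every floor of level $k$. This proves the first claim.

Towers of level $k+3$ have height at least $n$, and each $l_\alpha$ is the left endpoint of a floor. So for $|i|\le n$, the base point below $T^il_\alpha$ is the image of a left endpoint of some $I^{k+3}_\beta$ under $T_{k+3}^{e}$, with $|e|\le1$. The distance from $T^il_\alpha$ to the left end of its floor is therefore $\langle z,\lambda^{k+3}\rangle$, with $z\in\mathbb Z^d$ and $|z|\le3$.

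The floors tile $I$. So every element of $(\mathcal E_n-\mathcal E_n)\cap[-R/n,R/n]$ has the form $\langle z,\lambda^{k+3}\rangle$ with $z\in\mathbb Z^d$ and $|z|\le C(R+1)$. Now apply (R3c). ∎

Let $J=[u,u+\ell)$ be any interval of the partition of $I$ by the points $T^{-j}l_\alpha$, $0\le j<n$. By Lemma 6.2, $\ell\asymp1/n$. The maps $T^j$, $0\le j\le n$, are translations on $J$. For $j<n$, define $\alpha(j)$ by $T^jJ\subset I_{\alpha(j)}$, and put
$$p_j^+=\frac{T^ju-l_{\alpha(j)}}\ell\ge0,\qquad p_j^-=\frac{r_{\alpha(j)}-T^ju-\ell}\ell\ge0 .$$
Call $p_j^\pm$ *active* if $P^\pm_{\alpha(j)}\ne0$.

**Lemma 6.3.** *For each choice of sign:*

1. *Each unit interval contains $O(1)$ of the $p_j^\pm$, counted with multiplicity. Each $p_j^\pm$ is either $0$ or at least $c>0$.*
2. *For every $\alpha$ there is $j$ with $\alpha(j)=\alpha$ and $p_j^\pm\le C$.*
3. *For each $R$ there is $c'_R>0$ such that, for large $n$, active numbers $p_i^\pm,p_j^\pm\le R$ with $i\ne j$ differ by at least $c'_R$.*

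*Proof.* The points $T^ju$ are distinct elements of $\mathcal E_n$. The numbers $0$, $\ell$, $\ell p_j^+$ and $\ell(p_j^-+1)$ belong to $\mathcal E_n-\mathcal E_n$. So Lemma 6.2 gives (1) and (2), and reduces (3) to excluding exact equality.

Suppose $p_i^+=p_j^+\le R$ with $i<j$. Let $\gamma$ be the visit vector from $T^iu$ to $T^ju$. Then
$$\langle\Omega^t\gamma,\lambda\rangle=T^ju-T^iu=l_{\alpha(j)}-l_{\alpha(i)}.$$
Rational independence gives $|\Omega^t\gamma|\le1$. But $\gamma=(j-i)\lambda+o(j-i)$ and $\Omega^t\lambda=-\Omega\lambda\ne0$. So $j-i$ is bounded independently of $n$.

For large $n$, the map $T^{j-i}$ is therefore a translation on $[l_{\alpha(i)},l_{\alpha(i)}+R\ell]$. It follows that $T^{j-i}l_{\alpha(i)}=l_{\alpha(j)}$. Keane's condition forces $\alpha(i)=\pi_1^{-1}(1)$ and $\alpha(j)=\pi_0^{-1}(1)$. By the geometric type condition, one of the two numbers is inactive.

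For the minus sign, use the left-continuous version of $T$. Its mirror image is an irreducible IET with rationally independent lengths, so the same argument applies. ∎

For $0<y<1$ define
$$\Psi(y)=\sum_{j<n}\Big[P^+_{\alpha(j)}\big(\ell(p_j^++y)\big)+P^-_{\alpha(j)}\big(\ell(p_j^-+1-y)\big)\Big]+S_n\varphi_{\rm ac}(u)+n\ell y\int\varphi_{\rm ac}' .$$
Then, uniformly in $J$ and $y$,
$$S_n\varphi(u+\ell y)=\Psi(y)+o(1)\qquad(n\to\infty). \tag{6.1}$$
Indeed, the error is at most $\int_J|S_nv-n\int v|$, where $v=\varphi_{\rm ac}'$. For continuous $v$, this tends to zero by unique ergodicity. For general $v$ it is at most $C\|v\|_1$, because the intervals $T^jJ$ have bounded overlap. Approximation in $L^1$ proves (6.1).

### 6.3 Oscillation

Here $D$ denotes differentiation in $y$.

**Lemma 6.4.** *Take any sequence of good times $n\to\infty$, intervals $J$ as above, and points $y_n\in(0,1)$. Along a subsequence there are an integer $q\ge1$, a constant $C$, and closed intervals $L_n\subset(0,1)$ with endpoint $y_n$, such that*
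$$\max_{L_n}|D^q\Psi|\le C\min_{L_n}|D^q\Psi|,\qquad |L_n|^q\min_{L_n}|D^q\Psi|\ge1/C. \tag{6.2}$$

*Proof.* If all $P^\pm_\alpha$ vanish, then $\Psi$ is affine with slope of size $\asymp1$. Take $q=1$ and $|L_n|=1/3$.

Otherwise, let $b$ be the largest exponent occurring in the $P_\alpha^\pm$, and put $A=\ell^{-b}\ge1$. List the active numbers of each sign in increasing order. Pass to a subsequence along which each entry of the list converges (possibly to infinity) and has an eventually constant letter, and along which $y_n\to y_*$.

We have $D^2\kappa_{b'}(\ell(p+y))=\ell^{-b'}\kappa_{b'}''(p+y)$. By Lemma 6.3(1), the tails of the sum defining $A^{-1}D^2\Psi$ are uniformly small, as are their derivatives. Hence $A^{-1}D^2\Psi$ converges, locally uniformly on $(0,1)$ with all derivatives, to a function
$$G(y)=\sum_ic_i^+\kappa_b''(\bar p_i^++y)+\sum_ic_i^-\kappa_b''(\bar p_i^-+1-y).$$
We retain only the terms with $c_i^\pm\neq0$. By Lemma 6.3, there is at least one such term, and the poles $-\bar p_i^+$ and $1+\bar p_i^-$ are distinct and locally finite. The formula defines an analytic function on the largest pole-free interval containing $(0,1)$. This function is unbounded at each finite endpoint of that interval. So $G\not\equiv0$ on $(0,1)$.

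If $0<y_*<1$, choose $q\ge2$ with $D^{q-2}G(y_*)\ne0$. Then $L_n=[y_n,y_n+r]$ works for a small fixed $r$.

Suppose $y_*=0$; the case $y_*=1$ is symmetric. Write $\Psi=\Psi_1+\Psi_2$, where $\Psi_1(y)=P^+_{\alpha(j)}(\ell y)$ if some active $p_j^+$ equals $0$, and $\Psi_1=0$ otherwise. We may assume that the same alternative holds for all $n$. By Lemma 6.3(1), $A^{-1}D^2\Psi_2$ converges on $[0,1/2]$, with all derivatives, to an analytic function $G_2$. If $\Psi_1\ne0$ and $b'$ is its largest exponent, then for each $q\ge1$
$$|D^q\Psi_1(y)|\asymp(\ell y)^{-b'}y^{-q}\qquad(0<y\le1). \tag{6.3}$$

Suppose first that $A^{-1}|D^q\Psi_1(y_n)|\to\infty$ along a subsequence, for some $q\ge2$. Then $D^q\Psi_1$ dominates $D^q\Psi_2$ on $L_n=[y_n,2y_n]$, and (6.3) gives (6.2).

Otherwise, $D^q\Psi_1(y_n)=O(A)$ for every $q\ge2$. Comparing (6.3) for $q$ and $q+1$, we get $D^q\Psi_1=O(y_nA)=o(A)$ on $[y_n,1/2]$. So $G_2=G\not\equiv0$. Choose $q\ge2$ with $D^{q-2}G_2(0)\ne0$, and take $L_n=[y_n,y_n+r]$ with $r$ small and fixed. ∎

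The first inequality of (6.2) implies that every subinterval $L\subset L_n$ satisfies
$$|L|^q\min_L|D^q\Psi|+|L|\max_L|D\Psi|\le C'\operatorname{osc}_L\Psi, \tag{6.4}$$
where $C'\ge1$ depends only on $q$ and $C$. To see this, rescale $L$ to $[0,1]$ and the oscillation to $1$. The mean value theorem for $q$-th finite differences bounds $D^q\Psi$ at one point, hence everywhere. The Taylor polynomial of degree $q-1$ of $\Psi-\Psi(0)$ is then bounded on $[0,1]$. So its coefficients are bounded, and therefore $D\Psi$ is bounded.

### 6.4 Conclusion

A number $t$ is an *essential value* of $\varphi$ if, for every set $U$ of positive measure and every $\epsilon>0$, there is $n\in\mathbb Z$ such that $U\cap T^{-n}U\cap\{|S_n\varphi-t|<\epsilon\}$ has positive measure. The essential values form a closed subgroup of $\mathbb R$, and $T_\varphi$ is ergodic if and only if this subgroup is $\mathbb R$ [Sc].

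Suppose $T_\varphi$ is not ergodic. Then there are positive numbers $t_i\to0$ that are not essential values. Using both $n$ and $-n$, we obtain $0<\epsilon_i<t_i$ and sets $U_i$ of positive measure such that, for every $n$,
$$\big||S_n\varphi|-t_i\big|\ge4\epsilon_i\quad\text{almost everywhere on }U_i\cap T^{-n}U_i. \tag{6.5}$$
By the Lebesgue density theorem, there is $U_i'\subset U_i$ of positive measure such that $U_i$ has density at least $1-\epsilon_i$ in every sufficiently short interval meeting $U_i'$.

By Lemma 6.1, choose a good time $n_i$ and a point $x_i\in U_i'\cap T^{-n_i}U_i'$ with $|S_{n_i}\varphi(x_i)|<\epsilon_i$. Let $J=[u,u+\ell)$ be the partition interval containing $x_i$, and write $x_i=u+\ell y_i$. We take $n_i\to\infty$ so fast that the density statement applies to all lengths up to $\ell$, and that the error in (6.1) is at most $\epsilon_i$. In particular $|\Psi(y_i)|<2\epsilon_i$.

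Pass to the subsequence given by Lemma 6.4. By (6.2) and (6.4), the oscillation of $\Psi$ on $L_{n_i}$ is bounded below. So for large $i$, as $y$ moves from $y_i$ into $L_{n_i}$, there is a first point at which $|\Psi(y)-\Psi(y_i)|=t_i$. Let $L$ be the interval between $y_i$ and this point. By (6.4), $|D\Psi|\le2C't_i/|L|$ on $L$. Hence, on a proportion at least $\epsilon_i/(2C't_i)$ of $L$,
$$\big||S_{n_i}\varphi(u+\ell y)|-t_i\big|<4\epsilon_i .$$

On the other hand, $u+\ell L$ contains $x_i$, and its translate under $T^{n_i}$ contains $T^{n_i}x_i$. So all but a proportion $2\epsilon_i$ of $u+\ell L$ lies in $U_i\cap T^{-n_i}U_i$. Once $4C't_i<1$, this contradicts (6.5). Theorem C is proved. ∎

## 7. Flows

In a minimal component, choose a transversal $I$ as in [FU1, §6.1]. Its left endpoint lies on an incoming separatrix and its right endpoint on an outgoing one, and the segments joining these points to their saddles do not cross $I$. Parametrize $I$ by the transverse measure, and let $T$ be the return IET. Let $\varphi_f(x)$ be the integral of $f$ along the orbit of $x$ until its first return.

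Then $\varphi_f$ has mean zero, and $\Phi^f$ is a special flow over $T_{\varphi_f}$. So $\Phi^f$ is ergodic if and only if $T_{\varphi_f}$ is, and $\Phi^f$ is measurably reducible if $\varphi_f$ is a coboundary. Expansions of $\varphi_f$ near saddles are known (see [FU1] and [BFT, §2]). We derive the form we need.

**Lemma 7.1.** *Under the hypotheses of Theorem B, $\varphi_f$ is admissible and $(\varphi_f)_{\rm ac}'$ is tame.*

*Proof.* Consider an orbit starting at a small distance $s>0$ from an endpoint of some $I_\alpha$. Before returning, it crosses a fixed finite list of saddle sectors. The list is empty to the right of $l_{\pi_1^{-1}(1)}$ and to the left of $r_{\pi_0^{-1}(d)}$, which gives the geometric type condition. The part of the orbit outside the sectors contributes a function that is $C^2$ up to $s=0$.

Consider a sector of a saddle of multiplicity $m$, with area form $V\,dx\wedge dy$. In the coordinate $w=z^m=\tau\pm is$, its contribution is
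$$\int_{-\tau_0}^{\tau_0}\frac{(fV)(w^{1/m})}{m^2|w|^{2-2/m}}\,d\tau .$$
Write $fV=F_0+\dots+F_{m-2}+R$, where $F_k$ is the homogeneous Taylor term of degree $k$.

For $j\le2$, the $j$-th derivatives of $R$ are $O(|z|^{m-1-j})$. So the second $s$-derivative of the corresponding integrand is $O(|w|^{1/m-3})$. The contribution of $R$ therefore has second derivative $O(s^{1/m-2})$. It is absolutely continuous, and its derivative is tame by (3.1).

The integrand $G_k(\tau,s)$ corresponding to $F_k$ is smooth on $\{s\geq0\}$ away from the origin. It is homogeneous of degree $-1-b$, where $b=(m-2-k)/m\in[0,1)$. If $b>0$, its contribution is
$$s^{-b}\int_{\mathbb R}G_k(\tau,1)\,d\tau-\int_{|\tau|>\tau_0}G_k(\tau,s)\,d\tau,$$
and the last term is smooth up to $s=0$. If $b=0$, the substitution $\tau=s\tau'$ shows that the contribution has derivative
$$-s^{-1}\big(G_k(1,s/\tau_0)+G_k(-1,s/\tau_0)\big).$$
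So it equals a smooth function plus
$$m^{-2}\big(F_{m-2}(\zeta)+F_{m-2}(\zeta')\big)\,\kappa_0(s), \tag{7.1}$$
where $\zeta,\zeta'$ are the unit vectors along the sides of the sector. ∎

*Proof of Theorem B.* The dichotomy follows from Lemma 7.1 and Theorem C. If $\varphi_f$ is unbounded, then some $P^\pm_\alpha\ne0$, and C(1) applies.

The conjecture of [BFT] predicts ergodicity under two hypotheses. The first is that all distributions responsible for power growth, including the mean, vanish on $f$. The second is that some $\mathfrak C^{m-2}_{\sigma,\ell}(f)$ is nonzero, where $\sigma$ is a saddle of multiplicity $m$ and $\ell$ is a chain of its sectors joined by saddle loops.

Euler's reflection formula reduces their definition of $\mathfrak C^{m-2}_{\sigma,\ell}(f)$ to
$$(m-2)!\sum\big(F_{m-2}(\zeta)+F_{m-2}(\zeta')\big),$$
summed over the sectors of the chain. By (7.1), this is a nonzero multiple of the coefficient of $\kappa_0$ at the corresponding endpoint. So C(1) gives ergodicity. Of the first hypothesis, only the vanishing of the mean is needed. ∎

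*Proof of Theorem A.* There are no saddle connections, so each sector corresponds to its own one-sided endpoint. If $f(\sigma)\ne0$ at a saddle $\sigma$, the coefficient in (7.1) is $f(\sigma)V(0)/2\ne0$, and $\Phi^f$ is ergodic.

Suppose now that $f$ vanishes at all saddles. By Theorem C, either $\Phi^f$ is ergodic or $\varphi_f$ is a coboundary with continuous transfer function. In the second case $\Phi^f$ is reducible [FU1, §6.3]. The ergodic integrals of $f$ are unbounded in the first case and bounded in the second.

By [FU3, Theorem 1.3], for such $f$,
$$\int_0^tf(\phi_sx)\,ds=\sum_{i=1}^gD_i(f)\,u_i(t,x)+O(1),$$
where the exponents $\limsup_{t\to\infty}\log\|u_i(t,\cdot)\|_\infty/\log t$ are positive and distinct. So the ergodic integrals are bounded exactly when all the $D_i(f)$ vanish. ∎
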